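\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amsmath,amssymb,mathrsfs,indentfirst}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\sss}{\mathbf{s}}
\newcommand{\aaa}{\mathbf{a}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\ML}{\mathscr{L}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
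\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Global weak solutions and singular times of frame hydrodynamics for biaxial nematic liquid crystals in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the unforced frame hydrodynamics of biaxial nematics in $\R^3$, with arbitrary positive elastic constants and the full viscous stress. Every initial datum of finite energy admits a global weak solution. At almost every time its frame is locally $H^2$ outside a compact set of finite length, and the solution is smooth after a time proportional to the square of the initial energy. A smooth solution either blows up before that time or is global, and it always blows up if the frame has nonzero degree. In contrast with dimension two, for generic data every weak solution has infinitely many singular times.
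\end{abstract}

\section{Introduction}

The local orientation of a biaxial nematic liquid crystal is an orthonormal frame $\Fp\in SO(3)$, whereas that of a uniaxial nematic is a unit vector. In both cases the hydrodynamics couples a relaxation equation for the orientation with the Navier--Stokes equations. This paper is concerned with large solutions of the biaxial system in three space dimensions.

For the uniaxial Ericksen--Leslie model in the plane, global weak solutions with finitely many singular times were constructed in \cite{LLW,HX,HLW,WW}. In dimension three, Lin and Wang \cite{LW} obtained global weak solutions of a simplified one-constant model when the initial director lies in a hemisphere. For the same model, Huang, Lin, Liu and Wang \cite{HLLW} showed that topologically nontrivial data of small energy blow up. For general Frank constants, Lasarzik \cite{La} constructed measure-valued solutions.

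The biaxial system considered here was derived from a molecular theory by Li and Xu \cite{LX}. A simplified version was analyzed in the plane in \cite{LLWa}. The work closest to ours is that of Li, Wang and Xu \cite{LWX}. For the full system they proved local well-posedness with a blow-up criterion in $\R^2$ and $\R^3$, and the existence of global weak solutions with finitely many singular times in $\R^2$. Uniqueness of these planar solutions was then shown in \cite{LWX2}. Feng, Li and Zeng \cite{FLZ} obtained global strong solutions in $\R^2$ and $\R^3$ for data that are small in $H^{2s}$, $s\ge2$.

Our goal is a global theory in $\R^3$ without smallness of the data and without further restrictions on the coefficients. We construct global weak solutions and show that the blow-up allowed by the criterion of \cite{LWX} does occur. We also show that the finiteness of the set of singular times does not extend to dimension three.

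There are two main difficulties. First, the small energy regularity theory of harmonic maps and their heat flow \cite{Ev,Be,CS} rests on a monotonicity formula, and none is available for an anisotropic elastic energy. Second, the body force is a product of two factors which are merely bounded in $L^2$, so its weak limit cannot be identified from the energy bounds alone.

We fix some notation. The tangent space of $SO(3)$ at $\Fp=(\nn_1,\nn_2,\nn_3)$ has the orthogonal basis
\[
V_1=(0,\nn_3,-\nn_2),\qquad V_2=(-\nn_3,0,\nn_1),\qquad V_3=(\nn_2,-\nn_1,0).
\]
For $\xi\in\R^3$ put $V(\Fp)\xi=\xi_kV_k=\Fp\hat\xi$, where $\hat\xi$ is the skew matrix of $\xi\times\cdot$ and repeated indices are summed. A star on an operator denotes its adjoint, so $\frac12VV^*$ is the orthogonal projection onto the tangent space. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\R^3)$, and $\CH^1$ for the one-dimensional Hausdorff measure. For a ball $B$, $\lambda B$ is the concentric ball with $\lambda$ times the radius. Unless stated otherwise, $c$ and $C$ are positive constants depending only on the coefficients of the system.

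\subsection{Frame hydrodynamics}

Suppose that the twelve elastic constants are positive. Up to null Lagrangians, the elastic energy is then $\CF[\Fp]=\int_{\R^3}f(\Fp,\nabla\Fp)\ud x$, where (see \cite[Section 2]{LWX})
\[
f=\frac12\sum_{i}\gamma_i|\nabla\nn_i|^2+\frac12\sum_ik_i(\nabla\cdot\nn_i)^2+\frac12\sum_{i,j}k_{ij}(\nn_i\cdot\nabla\times\nn_j)^2,
\]
with $\gamma_i>0$ and $k_i,k_{ij}\ge0$. Thus $f=\frac12\BA(\Fp)\nabla\Fp\cdot\nabla\Fp$, where $\BA$ is smooth, symmetric and bounded below by $\gamma=\min_i\gamma_i$. The rotational derivatives $\tau_k=\ML_k\CF$ form a vector $\tau=\tau(\Fp)$. For every frame field of finite energy it is defined in the sense of distributions by
\begin{equation}\label{tau}
\tau_k=-\partial_j\Big(V_k\cdot\frac{\partial f}{\partial(\partial_j\Fp)}\Big)+\partial_jV_k\cdot\frac{\partial f}{\partial(\partial_j\Fp)}+V_k\cdot\frac{\partial f}{\partial\Fp}.
\end{equation}
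The last two terms are $O(|\nabla\Fp|^2)$.

After the time derivatives of the frame are eliminated from the viscous stress, the system of \cite{LX,LWX} reads
\begin{align}
\partial_t\Fp+\vv\cdot\nabla\Fp&=V(\Fp)\big(\CB(\Fp)\nabla\vv-\chi^{-1}\tau\big),\label{eq-p}\\
\partial_t\vv+\vv\cdot\nabla\vv+\nabla p&=\nabla\cdot\big(\CM(\Fp)\nabla\vv+\CB(\Fp)^*\tau\big)+\FF,\qquad\nabla\cdot\vv=0.\label{eq-v}
\end{align}
Here $(\nabla\vv)_{ij}=\partial_jv_i$, $\chi=\operatorname{diag}(\chi_1,\chi_2,\chi_3)$, and the body force is
\begin{equation}\label{force}
\FF_i=\tfrac12\partial_i\Fp\cdot V\tau=(\partial_i\nn_2\cdot\nn_3)\tau_1+(\partial_i\nn_3\cdot\nn_1)\tau_2+(\partial_i\nn_1\cdot\nn_2)\tau_3.
\end{equation}
The linear map $\CB$ and the symmetric linear map $\CM$ are given, for $X\in\R^{3\times3}$, by
\begin{align*}
(\CB X)_k&=\Big(\frac12\aaa_{4-k}+\frac{\eta_k}{\chi_k}\sss_{6-k}\Big)\cdot X,\qquad k=1,2,3,\\
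\CM X\cdot X&=\eta|X|^2+\beta_1(X\cdot\sss_1)^2+2\beta_0(X\cdot\sss_1)(X\cdot\sss_2)+\beta_2(X\cdot\sss_2)^2\\
&\quad+\sum_{k=1}^3\Big(\beta_{6-k}-\frac{\eta_k^2}{\chi_k}\Big)(X\cdot\sss_{6-k})^2.
\end{align*}
In these formulas $\sss_1=\nn_1\otimes\nn_1-\frac13I$ and $\sss_2=\nn_2\otimes\nn_2-\nn_3\otimes\nn_3$. The tensors $\sss_3,\sss_4,\sss_5$ are the symmetric parts of $\nn_1\otimes\nn_2$, $\nn_3\otimes\nn_1$, $\nn_2\otimes\nn_3$, and $\aaa_1,\aaa_2,\aaa_3$ are twice their skew parts. As in \cite{LWX} we assume
\[
\eta>0,\quad\chi_k>0,\quad\beta_1,\dots,\beta_5\ge0,\quad\beta_0^2\le\beta_1\beta_2,\quad\eta_k^2\le\beta_{6-k}\chi_k\quad(k=1,2,3),
\]
so that $\CM\ge\eta$. With $\|\tau\|_\chi^2=\langle\chi^{-1}\tau,\tau\rangle$, the energy and the dissipation are
\[
E=\CF[\Fp]+\tfrac12\|\vv\|^2,\qquad D=\langle\CM\nabla\vv,\nabla\vv\rangle+\|\tau\|_\chi^2.
\]
Initial data $(\Fp^{(0)},\vv^{(0)})$ always satisfy $\Fp^{(0)}\in SO(3)$ a.e.\ and $\nabla\cdot\vv^{(0)}=0$. Their energy is denoted by $E_0$, and we exclude the trivial case $E_0=0$.

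We shall use the following result \cite[Theorem 1.1 and Proposition 2.1]{LWX}. Let $(\nabla\Fp^{(0)},\vv^{(0)})\in H^{2s}(\R^3)$ for an integer $s\ge2$. Then there is a unique maximal solution with $(\nabla\Fp,\vv)\in C([0,T^*);H^{2s})$ and $\vv\in L^2_{\rm loc}([0,T^*);H^{2s+1})$, which we call the \emph{smooth solution}. It satisfies $E'=-D$, and
\begin{equation}\label{BKM}
T^*<\infty\quad\Longrightarrow\quad\int_0^{T^*}\big(\|\nabla\times\vv\|_{L^\infty}+\|\nabla\Fp\|_{L^\infty}^2\big)\ud t=\infty.
\end{equation}

\subsection{Main results}

A frame field with $\nabla\Fp\in H^1(\R^3)$ is continuous and has a limit at infinity. It therefore lifts, through the double cover $\mathbb S^3\to SO(3)$, to a map $\R^3\cup\{\infty\}\to\mathbb S^3$. We denote the degree of this map by $\deg\Fp$. The integral formula for the degree gives $|\deg\Fp|\le C\|\nabla\Fp\|_{L^3}^3$.

The first result describes the lifespan of smooth solutions.

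\begin{theorem}\label{thm-life}
There is a constant $C_*$, depending only on the coefficients, such that every smooth solution in $\R^3$ satisfies either $T^*\le C_*E_0^2$ or $T^*=\infty$. If $\deg\Fp^{(0)}\ne0$, then $T^*\le C_*E_0^2$.
\end{theorem}

By a \emph{weak solution} we mean a pair $\Fp\in C([0,\infty);L^2_{\rm loc}(\R^3,SO(3)))$, $\vv\in C_w([0,\infty);L^2(\R^3))$ that takes the initial data, satisfies
\begin{equation}\label{energy}
E(t)+\int_0^tD\ud t'\le E_0\qquad\text{for every }t\ge0,
\end{equation}
and solves \eqref{eq-p}--\eqref{eq-v} in the sense of distributions. In particular, the distribution $\tau(\Fp)$ belongs to $L^2(\R^3\times(0,\infty))$, and $\FF$ is the function \eqref{force}. No defect measure appears in the equations. Our main result is the following.

\begin{theorem}\label{thm-weak}
For all initial data on $\R^3$ with $E_0<\infty$, the system \eqref{eq-p}--\eqref{eq-v} has a global weak solution with the following properties.
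\begin{enumerate}
\item[(i)] For almost every $t>0$ there is a compact set $Z_t$ with $\CH^1(Z_t)\le CE_0$ such that $\Fp(t)\in H^2_{\rm loc}(\R^3\setminus Z_t)$.
\item[(ii)] The solution is smooth for $t\ge C_*E_0^2$. For these $t$ and all $m\ge0$,
\[
\|\nabla^{m+1}\Fp(t)\|^2+\|\nabla^m\vv(t)\|^2\le C_mE_0\,t^{-m}.
\]
\end{enumerate}
\end{theorem}

It is natural to ask whether, as in the plane, one can arrange that only finitely many times are singular. The answer is negative for every choice of the coefficients. Call $t>0$ a \emph{regular time} if $\|(\nabla\Fp,\vv)\|_{H^1}$ is bounded in a neighborhood of $t$, and a \emph{singular time} otherwise. Fix a constant frame $\Fp^*$. Let $\mathcal X$ be the complete metric space of initial data with $(\Fp^{(0)}-\Fp^*,\vv^{(0)})\in H^1(\R^3)\times L^2(\R^3)$.

\begin{theorem}\label{thm-sing}
There is a dense $G_\delta$ subset of $\mathcal X$ such that every weak solution with data in this set has singular times accumulating at $t=0$. Moreover, for each $N$ there is a set of smooth data, dense in $\mathcal X$, for which every weak solution has at least $N$ singular times.
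\end{theorem}

We state what is not proved here. We do not prove uniqueness of weak solutions, nor that the sets $Z_t$ lie in a small closed subset of space-time. The body force is understood in the form \eqref{force}, which is the form used in \cite{LWX}. For a regular frame it is the divergence of the Ericksen stress, as in the formulation of \cite{LW}, but we do not prove this identity across $Z_t$.

All three theorems rest on a small energy regularity result which needs no monotonicity formula (Proposition \ref{prop-eps}). To prove it we take a ball of nearly least scaled energy among those whose center is a point of concentration. After normalization, the concentrated energy converges to a measure carried by filaments. Balance of forces shows that a filament can be interrupted only by turning back, and this doubles the energy per unit length. The extremal choice of the ball leaves no room for doubling. The use of defect measures follows Lin \cite{Lin}. For anisotropic varifolds, density bounds without monotonicity have been obtained by different methods in \cite{DP,FT}.

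Given this result, Theorem \ref{thm-life} combines Leray's argument for eventual regularity \cite{Le} with the topological argument for blow-up of \cite{CD,HLLW}. For Theorem \ref{thm-weak} we use minimizing movements \cite{AGS}. The limit of the body force is identified by means of the Stokes paradox: a thin filament cannot exert a force on a fluid with bounded dissipation. We implement this by subtracting from a test field small divergence-free fields, at one scale after another, until it nearly vanishes where the energy concentrates.

Section \ref{sec-eps} contains the small energy regularity theory. Theorems \ref{thm-life}, \ref{thm-weak} and \ref{thm-sing} are proved in Sections \ref{sec-life}, \ref{sec-weak} and \ref{sec-sing}. The appendix treats the minimizers used in the approximation.

\section{Small energy regularity}\label{sec-eps}

In this section time plays no role. For a frame field $\Fp$ define the scaled energy and the elastic stress by
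\[
\theta(x,r)=\frac1r\int_{B_r(x)}f\ud y,\qquad S_{ij}=f\delta_{ij}-\partial_i\Fp\cdot\frac{\partial f}{\partial(\partial_j\Fp)}.
\]
Since $f$ is quadratic in $\nabla\Fp$ and the dimension is three,
\begin{equation}\label{trace}
\operatorname{tr}S=f,\qquad|S|\le Cf.
\end{equation}
We begin with the case in which $\theta$ is small at all scales.

\begin{lemma}\label{lem-H2}
If $\ve_1>0$ is small enough, the following holds. Let $\Fp\in H^2_{\rm loc}(B_r)$, and let $\theta(y,s)\le\ve_1$ whenever $B_s(y)\subset B_r$. Then
\begin{equation}\label{H2}
\int_{B_{r/2}}|\nabla^2\Fp|^2\le C\int_{B_r}\big(r^{-2}|\nabla\Fp|^2+|\tau|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $B\Subset B_r$ have radius $s$, and let $\varphi$ be a cutoff between $\frac12B$ and $\frac34B$. We have $\tau=-V^*\nabla\cdot(\BA\nabla\Fp)+O(|\nabla\Fp|^2)$, and the normal part of $\Delta\Fp$ is $O(|\nabla\Fp|^2)$. Multiply by $\varphi^2V^*\Delta\Fp$, integrate by parts twice and use $\BA\ge\gamma$. This gives
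\[
\int_{\frac12B}|\nabla^2\Fp|^2\le C\int_{\frac34B}\big(|\tau|^2+s^{-2}|\nabla\Fp|^2+|\nabla\Fp|^4\big).
\]
Let $w$ be $\nabla\Fp$ times a cutoff between $\frac34B$ and $\frac78B$. Then $\int_{B_\rho(x)}|w|^2\le C\ve_1\rho$ for all $x$ and $\rho$. Hence $|w|\le C\rho\,\mathsf M(\nabla w)+C\sqrt{\ve_1}/\rho$ a.e., where $\mathsf M$ is the maximal function. Optimizing in $\rho$ as in \cite{He}, we get $\|w\|_{L^4}^4\le C\ve_1\|\nabla w\|^2$. Therefore
\[
\int_{\frac12B}|\nabla^2\Fp|^2\le C\ve_1\int_B|\nabla^2\Fp|^2+C\int_B\big(|\tau|^2+s^{-2}|\nabla\Fp|^2\big).
\]
For $r'<r$ let $Q<\infty$ be the supremum of $s^2\int_{B_{s/2}(y)}|\nabla^2\Fp|^2$ over all $B_s(y)\subset B_{r'}$. Cover $B_{s/2}(y)$ by a fixed number of balls of radius $s/8$ centered in it. The last inequality yields $Q\le C\ve_1Q+C\int_{B_r}(|\nabla\Fp|^2+r^2|\tau|^2)$, and \eqref{H2} follows.
\end{proof}

We fix a small $\ve_1>0$ and a constant $C_1\ge1$, depending only on the coefficients, as required by Lemma \ref{lem-H2} and by the appendix. A frame field on $\R^3$ is called \emph{admissible} if it has the following two properties.
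\begin{enumerate}
\item[(A1)] $\CF[\Fp]<\infty$, $\tau\in L^2$, and $\partial_jS_{ij}=\FF_i$ in the sense of distributions.
\item[(A2)] There is $\Lambda>0$, depending on $\Fp$, with the following property. If $\theta(x,r)+\Lambda r\le2\ve_1$, then $\Fp$ is $H^2$ near $x$, and $\theta(x,s)\le C_1(\theta(x,r)+\Lambda r)$ for all $s\le r$.
\end{enumerate}
None of our estimates will depend on $\Lambda$. A field with $\nabla\Fp\in H^1$ is admissible, by the chain rule and the bound $\theta(x,s)\le Cs\|\nabla\Fp\|_{L^6}^2$. The rescaling $\Fp(x_0+r\,\cdot)$ preserves admissibility and multiplies $\|\tau\|^2$ by $r$.

We say that $B_r(x)$ is \emph{bad} if $\theta(x,s)>\ve_1$ for some $s\le r$. For an admissible field, (A2) shows that \eqref{H2} holds on every ball that contains no bad ball. It also shows that
\begin{equation}\label{qual}
\theta(x,r)+\Lambda r\ge\ve_1/C_1\qquad\text{if $B_r(x)$ is bad}.
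\end{equation}
The main result of this section replaces $\Lambda$ by $\|\tau\|^2$.

\begin{proposition}\label{prop-eps}
There is $\ve_0\in(0,\ve_1)$, depending only on the coefficients, such that every bad ball $B_r(x)$ of an admissible frame field satisfies
\[
\theta(x,r)+r\|\tau\|^2\ge\ve_0.
\]
\end{proposition}

\subsection{The concentration set}

Let $\Fp_n$ be admissible. Along a subsequence, the closures of the sets $\{(x,s):B_s(x)\text{ is bad for }\Fp_n\}$ converge in $\R^3\times[0,\infty)$ in the sense of Kuratowski. The \emph{concentration set} $Z$ consists of the points $x$ for which $(x,0)$ lies in the limit. It is closed, and each of its points is a limit of centers of bad balls whose radii tend to zero. Every other point has a neighborhood that contains no bad ball for large $n$.

We recall a density theorem \cite[Theorem 2.56]{AFP}. If a Radon measure $\mu$ satisfies $\limsup_{r\to0}\mu(\overline B_r(x))/(2r)\ge a$ at all points of a Borel set $Z$, then $\mu\ge a\CH^1|_Z$.

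\begin{lemma}\label{lem-limit}
Let $O$ be an open ball or half-space, and let $Z$ be the part of the concentration set that lies in $O$. Let $m_n\to0$ and $\|\tau(\Fp_n)\|^2=o(m_n)$. Suppose that $\mu_n=m_n^{-1}f(\Fp_n,\nabla\Fp_n)\ud x$ converges weakly in $O$ to a Radon measure $\mu$, and that
\begin{equation}\label{lower}
\mu(\overline B_r(x))\ge r(1-2r)\qquad\text{whenever }x\in Z,\ \overline B_r(x)\subset O.
\end{equation}
Then $\nu=\mu|_Z$ has support $Z$ and satisfies $\nu\ge\frac12\CH^1|_Z$. Moreover, there is a matrix-valued measure $\Sigma$ on $O$ with
\[
\nabla\cdot\Sigma=0,\qquad\operatorname{tr}\Sigma=\nu,\qquad|\Sigma|\le C\nu.
\]
\end{lemma}

\begin{proof}
The density theorem gives $\nu\ge\frac12\CH^1|_Z$. In particular $Z$ is Lebesgue null.

Let $u_n=m_n^{-1/2}(\Fp_n-\bar\Fp_n)$, where $\bar\Fp_n$ is the mean over a fixed ball compactly contained in $O$. Along a subsequence, $\Fp_n$ tends to a constant frame $\Fp_\infty$ in $L^2_{\rm loc}(O)$, and $u_n\rightharpoonup u$ in $H^1_{\rm loc}(O)$. Since $\partial_ju_n$ is tangent to $SO(3)$ at $\Fp_n$, the map $u$ takes values in the tangent space at $\Fp_\infty$. Divide \eqref{tau} by $\sqrt{m_n}$. The quadratic terms tend to zero in $L^1_{\rm loc}$, and so
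\begin{equation}\label{linear}
V(\Fp_\infty)^*\,\nabla\cdot\big(\BA(\Fp_\infty)\nabla u\big)=0.
\end{equation}
This is an elliptic system with constant coefficients. Hence $u$ is smooth, and the stress $S^0$ associated with $f(\Fp_\infty,\nabla u)$ is divergence free.

By \eqref{H2}, $u_n\to u$ strongly in $H^1_{\rm loc}(O\setminus Z)$. Thus $\mu=f(\Fp_\infty,\nabla u)\ud x+\nu$, and \eqref{lower} shows that $\nu$ has support $Z$. In the same way, a subsequence of $m_n^{-1}S(\Fp_n)\ud x$ converges to $S^0\ud x+\Sigma$, where $\Sigma$ is carried by $Z$. The limit is divergence free by (A1), because $m_n^{-1}\FF(\Fp_n)\to0$ in $L^1_{\rm loc}(O)$. The other two properties follow from \eqref{trace}.
\end{proof}

The next lemma says that a filament cannot have a free end.

\begin{lemma}\label{lem-cross}
In the setting of Lemma \ref{lem-limit}, let $g$ be either $|x|$ or an affine function with $|\nabla g|=1$. Let $0<a<b$, and suppose that $Z\cap\{g\le b\}$ is compact and $Z\cap\{g<a\}\ne\emptyset$. Then
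\begin{equation}\label{two}
\nu(\{a<g<b\})\ge b-a.
\end{equation}
Moreover, for almost every $s\in(a,b)$ there are $h\in(0,b-s)$ and two balls $U\Subset O$, with disjoint closures, each of which satisfies
\begin{equation}\label{cross}
Z\cap\overline U\cap\{s\le g\le s+h\}\subset\tfrac12U,\qquad g(Z\cap U)\supset(s,s+h).
\end{equation}
\end{lemma}

\begin{proof}
By Eilenberg's inequality \cite[2.10.11]{Fe},
\[
\int_a^b\#(Z\cap\{g=s\})\ud s\le\CH^1(Z\cap\{a<g<b\})\le2\nu(\{a<g<b\})<\infty.
\]
Thus for almost every $s$ the set $Z\cap\{g=s\}$ is finite, say $\{y_1,\dots,y_N\}$, and $\nu(\{s<g<s+k\})=O(k)$ as $k\to0$. Fix such an $s$. Choose balls $U_i\Subset O$ centered at $y_i$ with disjoint closures. Then choose $h$ so that $Z\cap\{s\le g\le s+h\}\subset\bigcup_i\frac12U_i$.

Let $\omega$ be smooth, equal to $1$ on $(-\infty,s]$ and to $0$ on $[s+h,\infty)$. Define the vectors
\[
T_i=-\int_{U_i}\omega'(g)\ud\Sigma\,\nabla g.
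\]
They do not depend on $\omega$. To see this, test $\nabla\cdot\Sigma=0$ with $(\omega_1-\omega_2)(g)$ times a cutoff between $\frac12U_i$ and $U_i$. Since $Z\cap\{g\le b\}$ is compact, we may also test with $\omega(g)$ and with $x\,\omega(g)$. We obtain $\sum_iT_i=0$ and
\[
\int\omega(g)\ud\nu=\sum_iy_i\cdot T_i-\sum_i\int_{U_i}\omega'(g)\,(x-y_i)\cdot\mathrm d\Sigma\,\nabla g.
\]
Take $\omega'$ supported in $(s,s+k)$ with $|\omega'|\le2/k$, and let $k\to0$. On the part of $Z$ that contributes to the last sum, $|x-y_i|\to0$ uniformly. Hence this sum tends to zero, and
\[
\sum_iy_i\cdot T_i=\nu(\{g\le s\})>0.
\]
So at least two of the $T_i$ are nonzero. In particular $N\ge2$, which gives \eqref{two}. If $Z\cap U_i$ missed a level $s'\in(s,s+h)$, we could concentrate $\omega'$ near $s'$ and conclude that $T_i=0$. This proves \eqref{cross}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-eps}}

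{\bf Step 1}. {\it An extremal ball}. Suppose that the proposition is false. After rescaling, there are admissible $\Fp_n$ for which $B_1=B_1(0)$ is bad and $\theta_n(0,1)+\|\tau_n\|^2\to0$. Choose positive numbers $b_n\to0$ with $\|\tau_n\|^2=o(b_n)$, and put
\[
m_n=\inf\{\theta_n(x,r)+b_nr:\ B_r(x)\subset B_1\text{ is bad for }\Fp_n\}.
\]
Then $m_n\to0$, and $m_n>0$ by \eqref{qual}. Take a ball that attains the infimum up to a factor $1+1/n$, and rescale it to $B_1$. This multiplies $\|\tau_n\|^2$ and $b_n$ by the same number, and afterwards $b_n\le2m_n$. With $\mu_n$ as in Lemma \ref{lem-limit}, we have arranged that $B_1$ is bad and
\begin{equation}\label{extremal}
\begin{gathered}
\|\tau_n\|^2=o(m_n),\qquad\mu_n(B_1)\le1+1/n,\\
\mu_n(B_r(x))\ge r(1-2r)\quad\text{for all bad }B_r(x)\subset B_1.
\end{gathered}
\end{equation}

{\bf Step 2}. {\it The first limit}. Along a subsequence, Lemma \ref{lem-limit} applies in $O=B_1$. A radius $s\le1$ with $\theta_n(0,s)>\ve_1$ satisfies $s\le2m_n/\ve_1$, so $0\in Z$. Hence \eqref{two} holds with $g=|x|$ for all $0<a<b<1$. Since $\mu(B_1)\le1$, it follows that $\mu(\{a\le|x|\le b\})\le b-a$. Thus one of the two balls in Lemma \ref{lem-cross}, which we call $U$, satisfies \eqref{cross} and
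\[
\mu\big(\overline U\cap\{s\le|x|\le s+h\}\big)\le h/2.
\]
For large $n$ the $\mu_n$-measure of this set is at most $\frac35h$. Let $s_n$ maximize the function $r\mapsto\mu_n(U\cap\{s<|x|<r\})-\frac45(r-s)$ on $[s,s+h]$. The maximum is nonnegative, so $s_n\le s+\frac34h$. Maximality gives
\begin{equation}\label{sun}
\mu_n\big(U\cap\{s_n<|x|<s_n+d\}\big)\le\tfrac45d\qquad\text{for all }0<d\le h/4.
\end{equation}
We may assume that $s_n\to s_\infty$.

{\bf Step 3}. {\it The bad ball nearest to the sphere $|x|=s_n$}. Define
\[
\rho_n=\inf\big\{|y|-s_n:\ y\in\tfrac34U,\ |y|>s_n,\ B_{|y|-s_n}(y)\text{ is bad for }\Fp_n\big\}.
\]
By \eqref{cross}, $Z\cap\frac12U$ meets every sphere of radius $s'\in(s_\infty,s+h)$. Hence $\rho_n\to0$. On the other hand, if $y\in\frac34U$ and $d=|y|-s_n>0$ is smaller than a fixed number, then \eqref{sun} gives
\begin{equation}\label{small}
\theta_n(y,d)\le2m_n.
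\end{equation}
Together with \eqref{qual}, this shows that $\rho_n>0$ for large $n$.

Choose $y_n$ as in the definition of $\rho_n$, with $d_n=|y_n|-s_n\le2\rho_n$. Along a subsequence $y_n\to y_\infty\in Z$ with $|y_\infty|=s_\infty$. By \eqref{cross}, $y_\infty\in\frac12U$.

{\bf Step 4}. {\it The second limit}. Consider $\tilde\Fp_n(x)=\Fp_n(y_n+d_nx)$, with the same normalizing constants $m_n$. Locally uniformly,
\[
\frac{|y_n+d_nx|-s_n}{d_n}\to g(x):=1+\frac{y_\infty}{|y_\infty|}\cdot x.
\]
By \eqref{extremal} and \eqref{sun}, Lemma \ref{lem-limit} applies to a subsequence in $O=\{g>0\}$. Its limit measure satisfies
\begin{equation}\label{slab}
\tilde\mu(\{0<g<b\})\le\tfrac45b\qquad\text{for all }b>0.
\end{equation}
The concentration set $\tilde Z\subset O$ contains $0$, because $B_1$ is bad for $\tilde\Fp_n$ and \eqref{small} holds. It does not meet $\{0<g<\frac12\}$, by the definition of $\rho_n$ and the inequality $\rho_n\ge d_n/2$. By \eqref{lower}, a closed ball of radius $\frac14$ centered on $\tilde Z$ has $\tilde\mu$-measure at least $\frac18$. In view of \eqref{slab}, $\tilde Z\cap\{g\le b\}$ is therefore bounded, hence compact, for every $b$. Now \eqref{two} and \eqref{slab} give $b-2\le\frac45b$ for all $b>2$, which is absurd. \qed

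\subsection{Consequences}

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] If $\Fp$ is admissible and $\theta(x,r)+r\|\tau\|^2<\ve_0/2$, then $B_{r/2}(x)$ contains no bad ball.
\item[(b)] If $\Fp$ is admissible and $\CF[\Fp]\,\|\tau\|^2\le\ve_0^2/16$, then $\|\nabla^2\Fp\|\le C\|\tau\|$.
\item[(c)] Let $\Fp_n$ be admissible, with $\limsup\CF[\Fp_n]\le\bar E<\infty$ and $\sup\|\tau(\Fp_n)\|<\infty$, and let $\Fp_n\to\Fp$ in $L^2_{\rm loc}$. Then $\tau(\Fp_n)\rightharpoonup\tau(\Fp)$ in $L^2$. Moreover, $\Fp\in H^2_{\rm loc}(\R^3\setminus Z)$ for a compact set $Z$ with $\CH^1(Z)\le C\bar E$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) If $B_{r/2}(x)$ contains a bad ball with center $y$, then $B_{r/2}(y)$ is bad. Since $\theta(y,r/2)\le2\theta(x,r)$, this contradicts Proposition \ref{prop-eps}.

(b) Let $r=4\CF[\Fp]/\ve_0$. No ball of radius $r$ is bad, by Proposition \ref{prop-eps}, and $\theta\le\ve_0/4$ on larger balls. So no ball is bad, and we let the radius tend to infinity in \eqref{H2}.

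(c) Take a subsequence along which $f(\Fp_n,\nabla\Fp_n)\ud x\rightharpoonup\mu$, $\tau(\Fp_n)\rightharpoonup\bar\tau$, and the concentration set $Z$ is defined. By Proposition \ref{prop-eps}, $\mu(\overline B_r(x))\ge\ve_0r/2$ for $x\in Z$ and all $r$ below a fixed number. Since $\mu(\R^3)\le\bar E$, the set $Z$ is compact and $\CH^1(Z)\le4\bar E/\ve_0$.

Off $Z$ the sequence is locally bounded in $H^2$ for large $n$, so $\tau(\Fp)=\bar\tau$ there. A compact subset of $\R^3$ of finite length has zero capacity \cite[Section 4.7]{EG}. Hence there are smooth $0\le\varphi_j\le1$, equal to $1$ near $Z$, with $\varphi_j\to0$ a.e.\ and $\|\nabla\varphi_j\|\to0$. Test \eqref{tau} with $(1-\varphi_j)\xi$, where $\xi\in C_c^\infty$, and let $j\to\infty$. This gives $\tau(\Fp)=\bar\tau$ on $\R^3$. Since the limit is identified, the whole sequence converges.
\end{proof}

We also need to know that a set of small length carries little energy.

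\begin{lemma}\label{lem-hole}
There is $\sigma>0$ with the following property. If $\Fp$ is admissible and $W$ is a finite union of balls whose radii have sum at most $\kappa\le1$, then
\[
\int_Wf\le\kappa^\sigma\big(\CF[\Fp]+\|\FF\|_{L^1}\big).
\]
\end{lemma}

\begin{proof}
Test (A1) with radial vector fields and use \eqref{trace}. For every center and almost every $r$ we get
\[
\int_{B_r}f\le C_0r\int_{\partial B_r}f+r\int_{B_r}|\FF|,\qquad C_0\ge1.
\]
We use the ball growth construction of \cite{Je,Sa}. Whenever two closed balls meet, replace them by one ball that contains both and whose radius is the sum of their radii. As long as the balls are disjoint, let all radii grow in proportion to $e^t$. This produces an increasing family of sets $W_t\supset W$, each a disjoint union of balls of total radius at most $\kappa e^t$.

Between the finitely many merging times, $w(t)=\int_{W_t}f$ is absolutely continuous and satisfies $w\le C_0w'+\kappa e^t\|\FF\|_{L^1}$. At those times it can only jump upwards. Hence $w(0)\le e^{-t/C_0}\CF[\Fp]+\kappa e^t\|\FF\|_{L^1}$. Take $e^t=\kappa^{-1/2}$ and $\sigma=1/(2C_0)$.
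\end{proof}

\section{Lifespan and blow-up of smooth solutions}\label{sec-life}

\subsection{A priori regularity estimates}

Put $U=(\nabla\Fp,\vv)$ and $Y_m=\|\nabla^mU\|^2$, and define
\[
\CE_m=\frac12\sum_{|\alpha|=m}\big(\langle\BA(\Fp)\nabla\partial^\alpha\Fp,\nabla\partial^\alpha\Fp\rangle+\|\partial^\alpha\vv\|^2\big).
\]
This quantity is comparable to $Y_m$. The cancellation in the next lemma is the one used in \cite{LWX,FLZ}. We need the remainder in a scale invariant form.

\begin{lemma}\label{lem-high}
Let $m\ge1$. A solution with $U\in C_tH^{m+2}$ satisfies
\begin{equation}\label{high}
\CE_m'+c_mY_{m+1}\le C_mY_1^{2m+1}.
\end{equation}
\end{lemma}

\begin{proof}
Give $\nabla^aU$ the weight $a+1$, and consider products of such factors whose coefficients are smooth functions of $\Fp$. Let $\CN$ denote any sum of products of total weight $m+2$ with at least two factors. Let $\CR$ denote any sum of integrals of products of total weight $2m+4$ with at least three factors, each having $a\le m+1$.

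For $|\alpha|=m$ put $H^\alpha=-\nabla\cdot(\BA\nabla\partial^\alpha\Fp)$. Then $\partial^\alpha\tau=V^*H^\alpha+\CN$. Using $\FF=\nabla\cdot S$, we find
\begin{align*}
\partial_t\partial^\alpha\Fp&=V\big(\CB\nabla\partial^\alpha\vv-\chi^{-1}V^*H^\alpha\big)+\CN,\\
\partial_t\partial^\alpha\vv+\nabla\partial^\alpha p&=\nabla\cdot\big(\CM\nabla\partial^\alpha\vv+\CB^*V^*H^\alpha+\CN\big).
\end{align*}
Pair these equations with $H^\alpha$ and $\partial^\alpha\vv$. The terms containing $\CB$ cancel. The term of $\CE_m'$ in which $\partial_t$ falls on $\BA(\Fp)$ is of type $\CR$. Thus
\[
\CE_m'+\sum_{|\alpha|=m}\big(\|V^*H^\alpha\|_\chi^2+\eta\|\nabla\partial^\alpha\vv\|^2\big)\le\CR.
\]
Differentiating $(I-\frac12VV^*)\partial_j\Fp=0$ shows that the normal part of $\Delta\partial^\alpha\Fp$ is of type $\CN$. Integration by parts therefore gives
\[
\gamma\|\nabla^2\partial^\alpha\Fp\|^2\le-\langle H^\alpha,\Delta\partial^\alpha\Fp\rangle+\CR\le C\|V^*H^\alpha\|\,\|\Delta\partial^\alpha\Fp\|+\CR.
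\]
Hence $\CE_m'+c_mY_{m+1}\le\CR$.

Consider a term of $\CR$ with factors $\nabla^{a_j}U$, $1\le j\le l$, where $l\ge3$. Put $q_j=(2m+4)/(a_j+1)$ and $s_j=a_j+\frac32-\frac3{q_j}$. Then $\sum_j1/q_j=1$, $q_j\ge2$ and $1\le s_j\le m+1$. By the inequalities of H\"older and Sobolev and by interpolation, the term is at most
\[
C_m\prod_j\|U\|_{\dot H^{s_j}}\le C_mY_1^{(l-\vartheta)/2}Y_{m+1}^{\vartheta/2},\qquad\vartheta=\sum_j\frac{s_j-1}m=2-\frac{l-2}{2m}<2.
\]
Since $(l-\vartheta)/(2-\vartheta)=2m+1$, Young's inequality gives \eqref{high}.
\end{proof}

\begin{proposition}\label{prop-small}
There is $\ve_2>0$ with the following property. Let $U(0)\in H^1$ and $Y_0(0)Y_1(0)\le\ve_2$. Then $\deg\Fp^{(0)}=0$, and there is a weak solution which is smooth for $t>0$ and satisfies $Y_m(t)\le C_mE_0t^{-m}$ for $t\ge E_0^2$. If in addition $U(0)\in H^{2s}$ with $s\ge2$, then $T^*=\infty$.
\end{proposition}

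\begin{proof}
The degree vanishes because $\|\nabla\Fp\|_{L^3}^4\le CY_0Y_1$.

Suppose first that $U(0)\in H^{2s}$. We have $Y_1^3\le Y_0Y_1Y_2$ and $Y_0(t)\le CY_0(0)$. By \eqref{high} with $m=1$ and a continuity argument, $\CE_1'+cY_2\le0$ and $Y_0Y_1\le C\ve_2$ on $[0,T^*)$. By \eqref{high} with $m=2$, $Y_2$ is bounded and $Y_3$ is integrable on bounded time intervals. Thus \eqref{BKM} gives $T^*=\infty$.

The identity $|\nabla\Fp|^2=-\Fp\cdot\Delta\Fp$ implies $\|\tau\|^2\le CY_1$. So Corollary \ref{cor}(b) applies and gives $Y_1\le CD$. Since $\CE_1$ is nonincreasing and $\int D\le E_0$, we conclude that
\[
Y_1(t)\le C\min\{Y_1(0),E_0/t\}.
\]
Now let $U(0)$ lie in every Sobolev space, let $m\ge2$, and put $y=\sup_{[t/2,t]}Y_1$. From \eqref{high} and $Y_m\le Y_1^{1/m}Y_{m+1}^{1-1/m}$ we get
\[
\CE_m'+c_my^{-1/(m-1)}\CE_m^{m/(m-1)}\le C_my^{2m+1}\qquad\text{on }[t/2,t].
\]
Comparison with the corresponding ODE yields $Y_m(t)\le C_m(y\,t^{1-m}+y^{2m-1})$. For $t\ge E_0^2$ this is at most $C_mE_0t^{-m}$.

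For $U(0)\in H^1$, mollify the data and project the frame back to $SO(3)$. This is possible because $\Fp^{(0)}$ is uniformly continuous, and the resulting $U(0)$ converge in $H^1$. The bounds above are uniform, so a subsequence of the solutions converges to the required one.
\end{proof}

\subsection{Proof of Theorem \ref{thm-life}}

Let $T=C_*E_0^2/2$, where $C_*\ge2$ is to be chosen, and suppose that $T^*>T$. There is $t_0<T$ with $D(t_0)\le E_0/T$. At this time
\begin{equation}\label{goodtime}
E_0\big(\|\tau\|^2+\|\nabla\vv\|^2\big)\le C/C_*.
\end{equation}
If $C_*$ is large, Corollary \ref{cor}(b) gives $Y_0(t_0)Y_1(t_0)\le\ve_2$. By Proposition \ref{prop-small}, $T^*=\infty$ and $\deg\Fp(t_0)=0$. The degree is constant along a smooth solution, so $\deg\Fp^{(0)}=0$. \qed

\section{Global existence of weak solutions}\label{sec-weak}

In Subsections \ref{sub-app} and \ref{sub-force}, constants may also depend on $E_0$ and on a bounded time interval. They depend on the approximation index $n$ only when written as $C_n$. We denote by $J_k$ the convolution with a radial nonnegative mollifier at scale $2^{-k}$, supported in $B_{2^{-k}}$.

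\subsection{Construction of approximate solutions}\label{sub-app}

Equip $SO(3)$ with the left invariant metric in which $V\xi$ has squared length $\chi\xi\cdot\xi$, and let $d_\chi$ be its distance. Let $\omega$ be smooth with $0\le\omega'\le1$, equal to the identity near $0$ and constant beyond half the injectivity radius. The function $\Psi(\Fq,\Fp)=\frac12\omega(d_\chi(\Fq,\Fp))^2$ is smooth and comparable to $|\Fq-\Fp|^2$. Write $\ML\Psi=(V_k(\Fq)\cdot\partial_\Fq\Psi)_k$. The Riemannian gradient of $\Psi$ in $\Fq$ is $V\chi^{-1}\ML\Psi$, so
\begin{equation}\label{Psi}
\chi^{-1}\ML\Psi\cdot\ML\Psi\le2\Psi,\qquad V(\Fq)\chi^{-1}\ML\Psi=\Fq-\Fp+O(|\Fq-\Fp|^2).
\end{equation}
The following lemma is proved in the appendix.

\begin{lemma}\label{lem-min}
Let $\CF[\tilde\Fp]<\infty$ and $s>0$. The minimum
\begin{equation}\label{min}
e(s)=\min_\Fq\Big\{\CF[\Fq]+\frac1s\int\Psi(\Fq,\tilde\Fp)\ud x\Big\}
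\end{equation}
is attained. Every minimizer is admissible and satisfies $\tau(\Fq)=-s^{-1}\ML\Psi(\Fq,\tilde\Fp)$.
\end{lemma}

We use De Giorgi's variational interpolation \cite[Chapter 3]{AGS}. The function $e$ is concave in $1/s$ and bounded by $\CF[\tilde\Fp]$. At a point of differentiability, $-e'(s)=s^{-2}\int\Psi(\Fq,\tilde\Fp)$ for every minimizer $\Fq$. With \eqref{Psi} this gives
\begin{equation}\label{DG}
\tfrac12\|\tau(\Fq)\|_\chi^2\le-e'(s),\qquad e(h)-\int_0^he'(s)\ud s\le\CF[\tilde\Fp].
\end{equation}

{\bf Step 1}. {\it The scheme}. Fix $n$ and a time step $h=h_n\le4^{-n}$. Put $I_m=[mh,(m+1)h)$ and
\[
\CC(\Fp)\vv=J_n\Big[\CB(\Fp)\nabla J_n\vv-\tfrac12V(\Fp)^*(\vv\cdot\nabla J_n\Fp)\Big].
\]
This operator maps $L^2$ to $H^1\cap L^\infty$ with norm at most $C_n$. Start from $\Fp^0=\Fp^{(0)}$ and $\vv_n(0)=\vv^{(0)}$. Given $\Fp^m$ and $\vv_n(mh)$, let $\tau^m=\tau(\Fp^m)$, and solve on $I_m$
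\begin{equation}\label{app-v}
\partial_t\vv_n+J_n\vv_n\cdot\nabla\vv_n+\nabla p_n=\nabla\cdot\big(\CM(\Fp^m)\nabla\vv_n\big)-\CC(\Fp^m)^*\tau^m,\qquad\nabla\cdot\vv_n=0.
\end{equation}
The last term involves only $J_n\tau^m$, which lies in $L^2$ by \eqref{tau}, also for $m=0$. Equation \eqref{app-v} is Leray's regularization of the Navier--Stokes equations, with a bounded elliptic viscosity tensor. The Galerkin method gives a solution in $C_tL^2\cap L^2_tH^1$ that satisfies the energy identity. Next put
\[
g^m=\frac1h\int_{I_m}\CC(\Fp^m)\vv_n\ud t,\qquad\tilde\Fp^m=\Fp^m\exp(h\hat g^m).
\]
Let $e_m$ be the function \eqref{min} for $\tilde\Fp=\tilde\Fp^m$, and let $\Fp^{m+1}$ be a minimizer for $s=h$. On $I_m$ we set $\Fp_n=\Fp^m$, $\tau_n=\tau^m$ and $Q_n(t)=-e_m'(t-mh)$.

{\bf Step 2}. {\it Uniform energy estimates}. Let $E^m$ be the energy of $(\Fp^m,\vv_n(mh))$, and suppose that $E^m\le E_0+1$. Then $g^m$ is bounded by $C_n$ in $H^1\cap L^\infty$, and Taylor's formula gives
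\[
\CF[\tilde\Fp^m]\le\CF[\Fp^m]+h\langle\tau^m,g^m\rangle+C_nh^2.
\]
The work of the last term of \eqref{app-v} over $I_m$ is exactly $-h\langle\tau^m,g^m\rangle$. With \eqref{DG} we obtain
\begin{equation}\label{app-energy}
E^{m+1}+\int_{I_m}\big(\langle\CM(\Fp_n)\nabla\vv_n,\nabla\vv_n\rangle+Q_n\big)\ud t+\frac1h\int\Psi(\Fp^{m+1},\tilde\Fp^m)\le E^m+C_nh^2.
\end{equation}
By \eqref{Psi}, the last term on the left is at least $\frac h2\|\tau^{m+1}\|_\chi^2$. Choose $h$ so small that $(n+1)C_nh\le1/n$, where $C_n$ is the largest of the $n$-dependent constants in this section, and so that $h\|J_n\tau^0\|^2\le1/n$. The scheme then runs up to time $n$, and the accumulated error in \eqref{app-energy} is at most $1/n$.

It follows that $\nabla\Fp_n$ and $\vv_n$ are bounded in $L^\infty_tL^2_x$, and that $\nabla\vv_n$, $J_n\tau_n$ and $1_{\{t\ge h\}}\tau_n$ are bounded in $L^2_{t,x}$. We have $|\tilde\Fp^m-\Fp^m|\le Ch|g^m|$ and $\|\vv_n\cdot\nabla J_n\Fp_n\|_{L^{3/2}}\le C\|\nabla\vv_n\|$. Moreover $\sum_mh^{-1}\|\Fp^{m+1}-\tilde\Fp^m\|^2\le C$. Hence there are functions $d_n\ge0$ such that
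\begin{equation}\label{time}
\|\Fp_n(t)-\Fp_n(t')\|_{L^2+L^{3/2}}\le\int_{t'-h}^td_n\quad(t'<t),\qquad\int d_n^2\le C.
\end{equation}
Computing $\CC^*$, we can write \eqref{app-v} as
\begin{equation}\label{app-v2}
\partial_t\vv_n+\nabla p_n=\FF_n+\Theta_n,\qquad(\FF_n)_i=\partial_iJ_n\Fp_n\cdot z_n,\qquad z_n=\tfrac12V(\Fp_n)J_n\tau_n,
\end{equation}
where
\[
\Theta_n=\nabla\cdot\big(\CM(\Fp_n)\nabla\vv_n+J_n(\CB(\Fp_n)^*J_n\tau_n)\big)-J_n\vv_n\cdot\nabla\vv_n.
\]
Here $z_n$ is bounded in $L^2_{t,x}$ and $\FF_n$ in $L^2_tL^1_x$. The term $\Theta_n$ is bounded in $L^1_t\dot H^{-1}$, since $\|J_n\vv_n\cdot\nabla\vv_n\|_{L^{6/5}}\le\|\vv_n\|_{L^3}\|\nabla\vv_n\|$. Finally, $\partial_t\vv_n$ is bounded in $L^2_tH^{-3}$.

{\bf Step 3}. {\it Compactness}. By the theorems of Arzel\`a--Ascoli and Aubin--Lions, there are $\Fp\in C_tL^2_{\rm loc}$, $\vv\in C_wL^2$ and a subsequence such that
\begin{equation}\label{conv}
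\begin{gathered}
\Fp_n(t)\to\Fp(t)\text{ in }L^2_{\rm loc},\qquad(\nabla\Fp_n,\vv_n)(t)\rightharpoonup(\nabla\Fp,\vv)(t)\text{ in }L^2\quad\text{for all }t,\\
\vv_n\to\vv\text{ in }L^2_{\rm loc}(\R^3\times[0,\infty)),\qquad\nabla\vv_n\rightharpoonup\nabla\vv\text{ in }L^2_{t,x}.
\end{gathered}
\end{equation}

\subsection{Convergence of the body force}\label{sub-force}

The next lemma halves a test field on a filament by subtracting a small divergence-free field. It uses the pointwise positivity of the Oseen tensor.

\begin{lemma}\label{lem-corr}
Given $c_0,\bar E>0$, there are $L_0$ and $C$ with the following property. Let $0<r<R$ with $L=\log(R/r)\ge L_0$. Let $\mu$ be a nonnegative measure of mass at most $\bar E$, and put
\[
A=\{x:\ \mu(B_s(x))\ge c_0s\text{ for all }s\in[r,R]\}.
\]
Let $\phi$ be a compactly supported vector field with $|\phi|\le1$ and $\Lip\phi\le1/R$. Then there are a divergence-free $\Phi\in C_c^\infty$, a vector field $\psi$ with $\Lip\psi\le1/r$, and a finite union $W$ of balls of total radius at most $CL^{-1/2}$, such that
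\begin{gather}
\|\nabla\Phi\|+R^{-2}\|\Phi\|_{\dot H^{-1}}+\|\phi-\Phi-\psi\|_{L^\infty}\le CL^{-1/2},\label{corr1}\\
|\psi|\le|\phi|\ \text{ on }\R^3,\qquad|\psi|\le\tfrac12|\phi|\ \text{ on }A\setminus W.\label{corr2}
\end{gather}
\end{lemma}

\begin{proof}
Divide lengths and $\mu$ by $R$. The two scales become $1$ and $e^{-L}$, and the mass is at most $\bar E/R$. Put $\rho=e^{-L/2}$.

At most $\bar EL^{-1/2}/R$ cubes of the unit lattice have mass greater than $L^{1/2}$. Let $W$ be the union of the balls of radius $2$ concentric with them. In the original variables $W$ has the required total radius. Let $\mu'$ be the restriction of $\mu$ to the other cubes, and let $K(x)=e^{-|x|}/(4\pi|x|)$ be the fundamental solution of $1-\Delta$. For $x\in A\setminus W$ and $|y-x|\le\rho$,
\[
K*\mu'(y)\ge c\int_\rho^1\frac{\mu(B_s(x))}{s^2}\ud s\ge c_1L.
\]
Hence $u=\min\{1,K*\mu'/(c_1L)\}$ equals $1$ on the $\rho$-neighborhood of $A\setminus W$. Since $u$ is a minimum of two supersolutions, $\zeta=(1-\Delta)u$ is a nonnegative measure, and $K*\zeta=u\le1$. Testing with cutoff functions gives
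\begin{equation}\label{zeta}
\zeta(\R^3)=\int u\le\frac C{RL},\qquad\zeta(B_1(x))\le C\int_{B_2(x)}u\le CL^{-1/2}\quad\text{for all }x.
\end{equation}

Let $\Gamma$ be $|x|/(8\pi)$ times a smooth cutoff between $B_{1/2}$ and $B_1$. Put $G=(\Delta\Gamma)I-\nabla^2\Gamma$. The columns of $G$ are divergence free, $G$ is supported in $B_1$, and $|G|\le CK$. Moreover
\[
G=G_0+O(e^{-|x|}),\qquad G_0=\frac12K(x)\Big(I+\frac{x\otimes x}{|x|^2}\Big).
\]
Define $\Phi$ as the mollification of $G*(\phi\zeta)$ at scale $\rho$. It is smooth, compactly supported and divergence free. Since $|G*(\phi\zeta)|\le Cu$, we have $|\nabla\Phi|\le C/\rho$.

As $\Delta^2\Gamma$ is minus a Dirac mass plus a smooth compactly supported function, the Fourier transform of $G$ is bounded by $C|\xi|^2(1+|\xi|)^{-4}$. Therefore
\[
\|\nabla\Phi\|^2+\|\Phi\|_{\dot H^{-1}}^2\le C\iint K(x-y)\,\phi(x)\cdot\phi(y)\ud\zeta(x)\ud\zeta(y)\le C\zeta(\R^3)\le\frac C{RL}.
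\]
Returning to the original variables multiplies the two terms on the left by $R$ and $R^5$. This gives the bounds on $\Phi$ in \eqref{corr1}.

Let $\mathsf P$ be the mollification of $G_0*\zeta$ at scale $\rho$. We have $\frac12uI\le G_0*\zeta\le uI$. So the symmetric matrix $\mathsf P$ satisfies $0\le\mathsf P\le I$ everywhere and $\mathsf P\ge\frac12I$ on $A\setminus W$. The product $|G(x-y)|\,|\phi(x)-\phi(y)|$ is bounded and vanishes for $|x-y|\ge1$. Hence \eqref{zeta} gives
\[
|\Phi-\mathsf P\phi|\le C(L^{-1/2}+\rho)\le\delta:=C'L^{-1/2}.
\]
Thus $|\phi-\Phi|\le|\phi|+\delta$ everywhere, and $|\phi-\Phi|\le\frac12|\phi|+\delta$ on $A\setminus W$. Let $\psi$ be the image of $\phi-\Phi$ under the $1$-Lipschitz map $w\mapsto(|w|-\delta)_+w/|w|$. Then \eqref{corr1} and \eqref{corr2} hold, and $\Lip\psi\le1+C/\rho\le e^L$ if $L_0$ is large.
\end{proof}

\begin{proposition}\label{prop-force}
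For every $\phi\in C_c^\infty(\R^3\times(0,\infty);\R^3)$,
\[
\iint\FF_n\cdot\phi-\iint(\phi\cdot\nabla\Fp)\cdot z_n\longrightarrow0\qquad\text{as }n\to\infty.
\]
\end{proposition}

\begin{proof}
We may assume $|\phi|\le1$, and we allow constants to depend on $\phi$. Put
\[
R_i=2^{-i^4},\qquad L_i=\log(R_i/R_{i+1})\ge i^3.
\]
Fix a large integer $j$, and let $\kappa=\sum_{i\ge j}L_i^{-1/2}\le Cj^{-1/2}$. For large $n$ the index $i$ will range over $j\le i\le N=\lfloor n^{1/4}\rfloor$, so that $R_i^2\ge h$. Constants will not depend on $j$ or $n$.

{\bf Step 1}. {\it Modification of the test field}. Consider the nested time grids $\mathcal G_i=t_*+R_i^2\mathbb Z$. The intervals of $\mathcal G_j$ that meet the time support of $\phi$ lie in a fixed compact interval $I_*\subset(0,\infty)$. The intervals of $\mathcal G_i$ contained in them are called the \emph{windows of generation $i$}. By averaging over $t_*\in[0,1]$, we choose $t_*$ so that
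\begin{equation}\label{grid}
\sum_{i=j}^NL_i^{-1/2}\sum_{t\in\mathcal G_i\cap I_*}R_i^2\|\nabla\vv_n(t)\|\le\kappa\int_{I_*}\|\nabla\vv_n\|\ud t\le C\kappa.
\end{equation}
In each window $I$ choose a time $t_I$ at which $\|\tau_n\|^2$ does not exceed its mean over $I$.

Let $\phi_j$ be obtained by freezing $\phi$ at one time in each window of generation $j$. Then $|\phi-\phi_j|\le C\kappa$. Suppose that $\phi_i$ is independent of time on each window $I$ of generation $i$, with $|\phi_i|\le1$ and $\Lip\phi_i\le1/R_i$. On $I$, apply Lemma \ref{lem-corr} to $\phi_i$ with
\[
R=R_i,\qquad r=R_{i+1},\qquad c_0=\ve_0/4,\qquad\mu=f(\Fp_n,\nabla\Fp_n)(t_I)\ud x.
\]
Call the resulting fields $\Phi_i$ and $\phi_{i+1}$, and the sets $A_I$ and $W_I$. Finally put $\psi=\phi_{N+1}$. Then $|\psi|\le1$, $\psi$ is supported in a fixed compact set, and $|\phi-\psi-\sum_i\Phi_i|\le C\kappa$. Since $\|\Phi_i(t)\|_{L^6}\le CL_i^{-1/2}$, it follows that
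\begin{equation}\label{close}
\|\phi-\psi\|_{L^2_{t,x}}\le C\kappa.
\end{equation}

On a window $I=[a,b)$ of generation $i$, test \eqref{app-v2} with $\Phi_i$. By \eqref{corr1},
\[
\Big|\int_I\langle\FF_n,\Phi_i\rangle\ud t\Big|\le CL_i^{-1/2}\Big(R_i^2\|\nabla\vv_n(a)\|+R_i^2\|\nabla\vv_n(b)\|+\int_I\|\Theta_n\|_{\dot H^{-1}}\ud t\Big).
\]
Sum over all windows, and use \eqref{grid} and the $L^1$ bound for $\FF_n$. We obtain
\begin{equation}\label{replace}
\Big|\iint\FF_n\cdot\phi-\iint(\psi\cdot\nabla J_n\Fp_n)\cdot z_n\Big|\le C\kappa.
\end{equation}

{\bf Step 2}. {\it Location of the high frequencies}. Put $P_k=J_{k+1}-J_k$ and $k_0=2j^4$. For $k_0\le k<n$ let
\[
\CI_k=\big\{i\in\mathbb N:\ \tfrac45k\le i^4,\ (i+1)^4\le\tfrac9{10}k\big\}.
\]
For large $j$ we have $\CI_k\subset[j,N]$ and $ck^{1/4}\le\#\CI_k\le k$. Let $\Omega_i$ be the union of the sets $(\R^3\setminus A_I)\times I$ over the windows of generation $i$. We claim that
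\begin{equation}\label{freq}
\|\nabla P_k\Fp_n\|_{L^2(\Omega_i)}\le C\big(R_i^{1/2}+2^{-k}R_{i+1}^{-1}+2^{3k/2}R_i^2\big)\le C2^{-k/10}\qquad(i\in\CI_k).
\end{equation}
The second inequality follows from the definition of $\CI_k$.

The windows with $R_i\|\tau_n(t_I)\|^2>\ve_0/4$ have total length at most $CR_i$. They account for the first term. Let $I$ be any other window, and let $x\notin A_I$. For $\Fp_n(t_I)$ there is $s\in[R_{i+1},R_i]$ with $\theta(x,s)<\ve_0/4$. By Corollary \ref{cor}(a), $B_{R_{i+1}/2}(x)$ contains no bad ball. Sum \eqref{H2} over a family of such balls with bounded overlap. We find that the integral of $|\nabla^2\Fp_n(t_I)|^2$ over the $R_{i+1}/8$-neighborhood of $\R^3\setminus A_I$ is at most $CR_{i+1}^{-2}$. Since $2^{-k}\le R_{i+1}/8$, Poincar\'e's inequality gives
\[
\|\nabla P_k\Fp_n(t_I)\|_{L^2(\R^3\setminus A_I)}\le C2^{-k}R_{i+1}^{-1}.
\]

It remains to pass from $t_I$ to an arbitrary $t\in I$. Let $I'$ be $I$ extended to the left by $h$, so that $|I'|\le2R_i^2$. By Young's inequality and \eqref{time},
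\[
\|\nabla P_k(\Fp_n(t)-\Fp_n(t_I))\|^2\le C2^{3k}\Big(\int_{I'}d_n\Big)^2\le C2^{3k}R_i^2\int_{I'}d_n^2.
\]
Integrating over $I$ and summing over the windows gives $C2^{3k}R_i^4$. This proves \eqref{freq}.

{\bf Step 3}. {\it Conclusion}. Let $\CW$ be the union of the sets $W_I\times I$ over all windows of all generations. By \eqref{corr2}, $|\psi|\le2^{-\#\CI_k}$ outside $\CW\cup\bigcup_{i\in\CI_k}\Omega_i$. Hence \eqref{freq} yields
\[
\|\psi\cdot\nabla(J_n-J_{k_0})\Fp_n\|_{L^2(\CW^c)}\le C\sum_{k\ge k_0}\big(k2^{-k/10}+2^{-ck^{1/4}}\big).
\]
Each time slice of $\CW$ is a finite union of balls of total radius at most $C\kappa$. Apply Lemma \ref{lem-hole} to its translates, use Jensen's inequality and integrate in time. This gives
\[
\|\nabla J_n\Fp_n\|_{L^2(\CW)}+\|\nabla J_{k_0}\Fp_n\|_{L^2(\CW)}\le C\kappa^{\sigma/2}.
\]
Thus $\psi\cdot\nabla(J_n-J_{k_0})\Fp_n\to0$ in $L^2_{t,x}$ as $j\to\infty$, uniformly for large $n$. Now write
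\begin{align*}
\psi\cdot\nabla J_n\Fp_n-\phi\cdot\nabla\Fp={}&\psi\cdot\nabla(J_n-J_{k_0})\Fp_n+\psi\cdot\nabla J_{k_0}(\Fp_n-\Fp)\\
&+\psi\cdot\nabla(J_{k_0}\Fp-\Fp)+(\psi-\phi)\cdot\nabla\Fp.
\end{align*}
For fixed $j$, the second term tends to zero in $L^2_{t,x}$ as $n\to\infty$, by \eqref{conv}. The third and fourth terms tend to zero as $j\to\infty$, uniformly in $n$. For the fourth we use \eqref{close} and $|\psi-\phi|\le2$. Since $z_n$ is bounded in $L^2_{t,x}$, the proposition follows from \eqref{replace} on letting first $n\to\infty$ and then $j\to\infty$.
\end{proof}

\subsection{Global existence and proof of Theorem \ref{thm-weak}}

{\bf Step 1}. {\it The rotational derivatives}. By \eqref{app-energy} and Fatou's lemma, $\liminf_n\|\tau_n(t)\|<\infty$ for almost every $t$. At such a time Corollary \ref{cor}(c) applies, with $\bar E=E_0$, to every subsequence along which $\|\tau_n(t)\|$ is bounded. This proves property (i). It also shows that $\tau=\tau(\Fp)$ belongs to $L^2_{t,x}$, and that all these subsequences converge weakly to $\tau(t)$.

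Let $\xi$ be a test function and let $\lambda>0$. By dominated convergence,
\[
\int1_{\{\|\tau_n\|\le\lambda\}}\langle\tau_n-\tau,\xi\rangle\ud t\to0.
\]
The remaining times have measure $O(\lambda^{-2})$ and contribute $O(\lambda^{-1})$. Hence $1_{\{t\ge h\}}\tau_n\rightharpoonup\tau$ in $L^2_{t,x}$. Consequently $J_n\tau_n\rightharpoonup\tau$ and $z_n\rightharpoonup\frac12V(\Fp)\tau$.

{\bf Step 2}. {\it The equations}. By Proposition \ref{prop-force}, $\FF_n\to\FF$ in the sense of distributions. The other terms of \eqref{app-v2} converge by \eqref{conv}, so \eqref{eq-v} holds. Next, Lemma \ref{lem-min} and \eqref{Psi} give
\[
\frac{\Fp^{m+1}-\Fp^m}h=V(\Fp^m)g^m-V(\Fp^{m+1})\chi^{-1}\tau^{m+1}+O\Big(h|g^m|^2+\frac{|\Fp^{m+1}-\tilde\Fp^m|^2}h\Big).
\]
The error tends to zero in $L^1_{t,x}$, by \eqref{app-energy} and the choice of $h$. By \eqref{conv}, $\CC(\Fp_n)\vv_n$ converges weakly in $L^{3/2}_{\rm loc}$ to $\CB\nabla\vv-\frac12V^*(\vv\cdot\nabla\Fp)$, and so do its time averages $g^m$. Since $\vv\cdot\nabla\Fp$ is tangent to $SO(3)$, we obtain \eqref{eq-p}.

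{\bf Step 3}. {\it The energy inequality}. For $t$ in the interior of $I_m$, let $\Fq_n$ be a minimizer for $e_m(t-mh)$. Then $\|\Fq_n-\tilde\Fp^m\|^2=O(h)$ and $\|\tilde\Fp^m-\Fp^m\|\le C_nh$, so $\Fq_n\to\Fp(t)$ in $L^2_{\rm loc}$. By \eqref{DG} and Corollary \ref{cor}(c),
\[
\tfrac12\|\tau(t)\|_\chi^2\le\liminf_nQ_n(t)\qquad\text{for almost every }t.
\]
Sum \eqref{app-energy} over $m$, and use Fatou's lemma and weak lower semicontinuity. The term $Q_n$ and the term containing $\Psi$ each yield $\frac12\int_0^t\|\tau\|_\chi^2$. This proves \eqref{energy}.

{\bf Step 4}. {\it Eventual smoothness}. Let $T=C_*E_0^2/2$. By \eqref{app-energy} and Fatou's lemma, there is $t_0\in(0,T)$ with
\[
E_0\Big(\liminf_n\|\tau_n(t_0)\|^2+\|\nabla\vv(t_0)\|^2\Big)\le C/C_*,
\]
where $C$ depends only on the coefficients, as in \eqref{goodtime}. For $C_*$ large, Corollary \ref{cor}(b) applies to a subsequence of $\Fp_n(t_0)$. In the limit we get $(\nabla\Fp,\vv)(t_0)\in H^1$ and $Y_0(t_0)Y_1(t_0)\le\ve_2$.

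For $t\ge t_0$ we replace the solution by the one given by Proposition \ref{prop-small} with data $(\Fp,\vv)(t_0)$. The result is again a weak solution with property (i). For $t\ge2T$ we have $t-t_0\ge t/2\ge E_0^2$, which gives (ii). \qed

\section{Accumulation of singular times}\label{sec-sing}

We need two facts about maps into $\mathbb S^3$, which are also used in the appendix. First, every $\Fp\in H^1_{\rm loc}(\R^3,SO(3))$ has a lift $q\in H^1_{\rm loc}(\R^3,\mathbb S^3)$ \cite{BC}, and $|\nabla\Fp|^2=8|\nabla q|^2$. Second, we use the projection method of \cite{HKL2}. For $y\in\R^4$ with $|y|<\frac12$, let $\Pi_y(w)$ be the point where the ray from $y$ through $w$ meets $\mathbb S^3$. Then $\Pi_y$ is the identity on $\mathbb S^3$, and $|D\Pi_y(w)|\le C/|w-y|$. Since $|w-y|^{-2}$ is locally integrable in $\R^4$, a map $w\in H^1_{\rm loc}$ with values in $\R^4$ satisfies $\Pi_y(w)\in H^1_{\rm loc}$ for almost every $y$, and
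\begin{equation}\label{proj}
\int_{|y|<1/2}\int_\Omega|\nabla\Pi_y(w)|^2\ud x\ud y\le C\int_\Omega|\nabla w|^2\ud x
\end{equation}
for every measurable set $\Omega$.

Let $\mathcal X_N$ be the set of $(\bar\Fp,\bar\vv)\in\mathcal X$ such that $\bar\Fp-\Fp^*$ and $\bar\vv$ belong to $C_c^\infty$ and $\deg\bar\Fp=N$. The next lemma reflects the facts that $\pi_2(SO(3))=0$ and $\pi_3(SO(3))=\mathbb Z$; compare \cite{BZ}.

\begin{lemma}\label{lem-dense}
For every $N\in\mathbb Z$, the set $\mathcal X_N$ is dense in $\mathcal X$.
\end{lemma}

\begin{proof}
The approximation of the velocity is standard. Let $\Fp-\Fp^*\in H^1$, and let $q$ be a lift of $\Fp$. By Sobolev's inequality, $q-q^*\in L^6$ for a constant lift $q^*$ of $\Fp^*$. The set where $|q-q^*|>1$ has finite measure, and elsewhere $|q-q^*|\le C|\Fp-\Fp^*|$. Hence $q-q^*\in H^1$.

Take $w_n\in q^*+C_c^\infty$ with $w_n-q\to0$ in $H^1$, and put $\Omega_n=\{|w_n|<3/4\}$. Then $|\Omega_n|\to0$ and $\int_{\Omega_n}|\nabla w_n|^2\to0$. By \eqref{proj} we can choose $y_n$ outside the null set $w_n(\R^3)$ so that $\int_{\Omega_n}|\nabla\Pi_{y_n}(w_n)|^2\to0$. The maps $\Pi_y$ are uniformly smooth on $\{|w|\ge3/4\}$ and fix $\mathbb S^3$. Thus $\Pi_{y_n}(w_n)\in q^*+C_c^\infty$ and $\Pi_{y_n}(w_n)-q\to0$ in $H^1$.

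It remains to adjust the degree of a smooth $\Fp$. Let $\Fq$ be a smooth frame field, equal to $I$ outside $B_1$, of degree $N-\deg\Fp$. The matrix product $\Fp(x)\Fq(x/\ell)$ has degree $N$, and its distance from $\Fp$ in $H^1$ tends to zero as $\ell\to0$.
\end{proof}

\begin{lemma}\label{lem-deg}
Let $(\bar\Fp,\bar\vv)\in\mathcal X_N$. For all sufficiently small $\epsilon>0$, every weak solution whose data lie within distance $\epsilon$ of $(\bar\Fp,\bar\vv)$ has the following property. There is a set of times $t\in(0,\epsilon)$ of positive measure at which either $\nabla\Fp(t)\notin H^1$ or $\deg\Fp(t)=N$.
\end{lemma}

\begin{proof}
Constants may depend on $(\bar\Fp,\bar\vv)$. Let $t\le\epsilon\le1$ and $a=\int_0^t(1+D^{1/2})$, so that $a\le C$. The equations give
\[
\|\Fp(t)-\Fp^{(0)}\|_{L^2+L^{3/2}}+|\langle\vv(t)-\vv^{(0)},\bar\vv\rangle|\le Ca.
\]
As frames are bounded, this implies $\|\Fp(t)-\Fp^{(0)}\|^2\le Ca$.

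Expand $f$ to first order at $(\bar\Fp,\nabla\bar\Fp)$. The remainder is at least $\frac\gamma4|\nabla(\Fp-\bar\Fp)|^2-C|\Fp-\bar\Fp|^2$. The integral of the linear part is the pairing of $\Fp-\bar\Fp$ with a fixed function in $C_c^\infty$. Treating the kinetic energy in the same way, we get
\[
E(t)\ge E(\bar\Fp,\bar\vv)+c\|\Fp(t)-\bar\Fp\|_{H^1}^2-C(\epsilon+a).
\]
On the other hand $E_0\le E(\bar\Fp,\bar\vv)+C\epsilon$. By \eqref{energy} and Young's inequality,
\[
\|\Fp(t)-\bar\Fp\|_{H^1}^2+\int_0^tD\le C\epsilon\qquad\text{for }t\le\epsilon.
\]
Hence $\|\tau(t)\|^2\le C$ on a subset of $(0,\epsilon)$ of positive measure.

Suppose that $\nabla\Fp(t)\in H^1$ at such a time. Then $\Fp(t)$ is admissible, and $\theta(x,r)\le Cr^2+C\epsilon/r$ for all $x$ and $r$. Fix a small $r$, and then let $\epsilon$ be small. Corollary \ref{cor}(a) and \eqref{H2} give $\|\nabla^2\Fp(t)\|\le C$, with $C$ independent of $\epsilon$. By interpolation, $\|\Fp(t)-\bar\Fp\|_{L^\infty}\le C\epsilon^{1/4}$. For small $\epsilon$ the two frames are therefore homotopic.
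\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sing}]
For $N\in\mathbb Z$ and $j\ge1$, surround each point of $\mathcal X_N$ by an open ball whose radius $\epsilon<1/j$ is allowed by Lemma \ref{lem-deg}. Let $\mathcal O_{N,j}$ be the union of these balls. It is open, and it is dense by Lemma \ref{lem-dense}.

On an interval of regular times, $\Fp-\Fp^*$ is continuous in $L^2$ and locally bounded in $H^2$. It is therefore continuous in $L^\infty$, and $\deg\Fp(t)$ is constant.

By Baire's theorem, $\bigcap_{N,j}\mathcal O_{N,j}$ is a dense $G_\delta$ set. Consider a weak solution with data in this set. If an interval $(0,\delta)$ consisted of regular times, then by Lemma \ref{lem-deg} the degree would take every integer value on it. This is impossible, and the first assertion follows.

The set $\mathcal O_{0,1}\cap\dots\cap\mathcal O_{N,1}$ is open and dense, so its intersection with $\mathcal X_0$ is dense. Consider a weak solution with data in this intersection and with finitely many singular times. Its degree takes each of the values $0,\dots,N$ at some regular time. Hence it has at least $N$ singular times.
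\end{proof}

\appendix
\section{The proof of Lemma \ref{lem-min}}

A minimizer, which we now call $\Fp$, exists by the direct method. The variations $\Fp\exp(t\hat\xi)$ give $\tau=-s^{-1}\ML\Psi$, and this belongs to $L^2$ by \eqref{Psi}. For $X\in C_c^\infty$, the curve $t\mapsto\Fp(x+tX(x))$ is differentiable in $L^2_{\rm loc}$ at $t=0$, with derivative $X\cdot\nabla\Fp$. Along this curve the two terms in \eqref{min} have derivatives $-\int S\cdot\nabla X$ and $-\int\FF\cdot X$. This proves (A1).

For (A2) we follow the argument of Hardt, Kinderlehrer and Lin \cite{HKL,HKL2}. Since $\Psi$ and $\ML\Psi$ are bounded, there is $\Lambda=Cs^{-1/2}$ such that $|\tau|\le\Lambda^2$ and
\begin{equation}\label{almost}
\int_{B_r(x)}f(\Fp,\nabla\Fp)\le\int_{B_r(x)}f(\Fp',\nabla\Fp')+\Lambda^2r^3
\end{equation}
whenever $\Fp'=\Fp$ outside $B_r(x)$.

Let $q$ be a lift of $\Fp$, and let $\bar q$ be its mean on $B_r(x)$. For $r/2\le a<b\le r$, let $\varphi$ be a cutoff between $B_a(x)$ and $B_b(x)$. Use the frame corresponding to $\Pi_y(q-\varphi(q-\bar q))$ as a competitor on $B_b(x)$, with $y$ chosen by means of \eqref{proj}. Then
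\[
\int_{B_a}|\nabla q|^2\le C\int_{B_b\setminus B_a}|\nabla q|^2+\frac C{(b-a)^2}\int_{B_r}|q-\bar q|^2+C\Lambda^2r^3.
\]
Hole filling and the usual iteration \cite[Chapter V]{Gi} give
\begin{equation}\label{cacc}
\theta(x,r/2)\le Cr^{-3}\int_{B_r(x)}|q-\bar q|^2+C\Lambda^2r^2.
\end{equation}

Put $\Theta(x,r)=\theta(x,r)+\Lambda r$. We claim that there are $\lambda\in(0,\frac14)$ and $\ve>0$, depending only on the coefficients, such that
\begin{equation}\label{decay}
\Theta(x,r)\le\ve\quad\Longrightarrow\quad\Theta(x,\lambda r)\le\tfrac12\Theta(x,r).
\end{equation}
Suppose that for a given $\lambda$ no such $\ve$ exists. After rescaling there are counterexamples $\Fp_n$ with $x=0$, $r=1$ and $m_n=\Theta_n(0,1)\to0$. They satisfy $\Lambda_n\le m_n$ and $|\tau_n|\le m_n^2$. As in the proof of Lemma \ref{lem-limit}, a subsequence of $m_n^{-1/2}(\Fp_n-\bar\Fp_n)$ converges weakly in $H^1(B_1)$ to a solution $u$ of \eqref{linear} with $\int_{B_1}|\nabla u|^2\le C$. Thus $|\nabla u|\le C$ on $B_{1/2}$. The normalized lifts $m_n^{-1/2}(q_n-\bar q_n)$ converge strongly in $L^2(B_1)$, along a subsequence, to a map whose gradient is bounded by $C|\nabla u|$. Now \eqref{cacc} with $r=2\lambda$ gives
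\[
\limsup_n\Theta_n(0,\lambda)/m_n\le C\lambda^2+\lambda.
\]
This is less than $\frac12$ for a small fixed $\lambda$, which proves \eqref{decay}.

Iterating \eqref{decay}, we obtain $\beta>0$ such that $\Theta(x,r)\le\ve$ implies
\[
\theta(x,r')\le C_1(r'/r)^\beta\,\Theta(x,r)\qquad\text{for }r'\le r,\qquad C_1=2/\lambda.
\]
We require $4\ve_1\le\ve$. If $\Theta(x,r)\le2\ve_1$, this estimate applies at $x$. It also applies, with radius $r/2$, at every point of $B_{r/2}(x)$. By Morrey's lemma, $\Fp$ is H\"older continuous near $x$.

In a chart of $SO(3)$, $\Fp$ is then a continuous weak solution of an elliptic system $\nabla\cdot(a(w)\nabla w)=O(1+|\nabla w|^2)$ with smooth $a$. Such solutions have a H\"older continuous gradient \cite[Chapter VI]{Gi}. The system thus has Lipschitz coefficients and a bounded right-hand side, and difference quotients show that $\Fp$ is $H^2$ near $x$. This proves (A2). \qed

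\begin{thebibliography}{99}\small
\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{Be} F. Bethuel, On the singular set of stationary harmonic maps, \emph{Manuscripta Math.} 78 (1993).
\bibitem{BC} F. Bethuel and D. Chiron, Some questions related to the lifting problem in Sobolev spaces, \emph{Contemp. Math.} 446 (2007).
\bibitem{BZ} F. Bethuel and X. Zheng, Density of smooth functions between two manifolds in Sobolev spaces, \emph{J. Funct. Anal.} 80 (1988).
\bibitem{CD} Y. Chen and W.-Y. Ding, Blow-up and global existence for heat flows of harmonic maps, \emph{Invent. Math.} 99 (1990).
\bibitem{CS} Y. Chen and M. Struwe, Existence and partial regularity results for the heat flow for harmonic maps, \emph{Math. Z.} 201 (1989).
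\bibitem{DP} G. De Philippis and A. Pigati, Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds, arXiv:2601.10647.
\bibitem{Ev} L. C. Evans, Partial regularity for stationary harmonic maps into spheres, \emph{Arch. Ration. Mech. Anal.} 116 (1991).
\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.
\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem{FLZ} M. Feng, S. Li and Q. Zeng, Global strong solutions to the frame hydrodynamics for biaxial nematic phases, arXiv:2508.06376.
\bibitem{FT} B. Firester and R. Tsiamis, The anisotropic Michael--Simon inequality, arXiv:2608.31164.
\bibitem{Gi} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.
\bibitem{HKL} R. Hardt, D. Kinderlehrer and F.-H. Lin, Existence and partial regularity of static liquid crystal configurations, \emph{Comm. Math. Phys.} 105 (1986).
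\bibitem{HKL2} R. Hardt, D. Kinderlehrer and F.-H. Lin, Stable defects of minimizers of constrained variational principles, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 5 (1988).
\bibitem{He} L. I. Hedberg, On certain convolution inequalities, \emph{Proc. Amer. Math. Soc.} 36 (1972).
\bibitem{HX} M.-C. Hong and Z. Xin, Global existence of solutions of the liquid crystal flow for the Oseen--Frank model in $\R^2$, \emph{Adv. Math.} 231 (2012).
\bibitem{HLW} J. Huang, F.-H. Lin and C. Wang, Regularity and existence of global solutions to the Ericksen--Leslie system in $\R^2$, \emph{Comm. Math. Phys.} 331 (2014).
\bibitem{HLLW} T. Huang, F.-H. Lin, C. Liu and C. Wang, Finite time singularity of the nematic liquid crystal flow in dimension three, \emph{Arch. Ration. Mech. Anal.} 221 (2016).
\bibitem{Je} R. L. Jerrard, Lower bounds for generalized Ginzburg--Landau functionals, \emph{SIAM J. Math. Anal.} 30 (1999).
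\bibitem{La} R. Lasarzik, Measure-valued solutions to the Ericksen--Leslie model equipped with the Oseen--Frank energy, arXiv:1711.04638.
\bibitem{Le} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, \emph{Acta Math.} 63 (1934).
\bibitem{LWX} S. Li, C. Wang and J. Xu, Well-posedness of frame hydrodynamics for biaxial nematic liquid crystals, arXiv:2202.08998.
\bibitem{LWX2} S. Li, C. Wang and J. Xu, Uniqueness of global weak solutions to the frame hydrodynamics for biaxial nematic phases in $\R^2$, arXiv:2206.00247.
\bibitem{LX} S. Li and J. Xu, Frame hydrodynamics of biaxial nematics from molecular-theory-based tensor models, \emph{SIAM J. Appl. Math.} 83 (2023).
\bibitem{Lin} F.-H. Lin, Gradient estimates and blow-up analysis for stationary harmonic maps, \emph{Ann. of Math.} 149 (1999).
\bibitem{LLW} F.-H. Lin, J. Lin and C. Wang, Liquid crystal flows in two dimensions, \emph{Arch. Ration. Mech. Anal.} 197 (2010).
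\bibitem{LW} F.-H. Lin and C. Wang, Global existence of weak solutions of the nematic liquid crystal flow in dimension three, \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{LLWa} J. Lin, Y. Li and C. Wang, On static and hydrodynamic biaxial nematic liquid crystals, arXiv:2006.04207.
\bibitem{Sa} E. Sandier, Lower bounds for the energy of unit vector fields and applications, \emph{J. Funct. Anal.} 152 (1998).
\bibitem{WW} M. Wang and W. Wang, Global existence of weak solution for the 2-D Ericksen--Leslie system, \emph{Calc. Var. Partial Differential Equations} 51 (2014).
\end{thebibliography}

\end{document}
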